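\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Ap}{\mathbb{A}}
\newcommand{\MB}{\mathrm{M}_{\mathrm{B}}}
\newcommand{\MD}{\mathrm{M}_{\mathrm{Dol}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SAF}{\mathrm{SAF}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\LR}{\Lambda^2_{\QQ}\RR}
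\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}

\title{Equality of the symplectic and spectral ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact Riemann surface of genus $g\geq 2$. A divergent sequence of local systems on $X$ has two limits: a representation over a valued field and, through nonabelian Hodge theory, a spectral curve. We prove that the valuation of the $K_2$-symbol of the former is the Sah--Arnoux--Fathi invariant of the latter. The spectral curve may be singular, reducible or non-reduced. We deduce that the rank of Goldman's form on any algebraic subvariety of the character variety equals the rank of the K\"ahler form of the Hitchin base on its asymptotic cone. In particular, a subvariety is isotropic if and only if its cone is. The results hold for all reductive groups, and for parabolic Higgs bundles with rational weights.
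\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g\geq2$, with canonical bundle $K$ and fundamental group $\pi$. Nonabelian Hodge theory identifies the character variety $\MB=\mathrm{Hom}(\pi,\SL_N(\CC))/\!/\SL_N(\CC)$ with the moduli space $\MD$ of $\SL_N$-Higgs bundles. The Hitchin map thus becomes a proper continuous map
$$h:\MB\longrightarrow A=\bigoplus_{i=2}^N H^0(X,K^i),$$
which is far from algebraic. Scalars act on $A$ by $t\cdot(a_i)=(t^ia_i)$, and a subset $Z\subset\MB$ has an \emph{asymptotic cone}
$$\T(Z)=\big\{\lim t_n^{-1}\cdot h(z_n)\ :\ z_n\in Z,\ t_n\to+\infty\big\}\subset A .$$

We compare two integers attached to an algebraic subvariety $Z$. Its \emph{symplectic rank} is the generic rank of Goldman's form \cite{Go} on $Z$, and does not involve the complex structure of $X$. The second integer comes from spectral curves. For $a\in A$, let $\Sigma_a$ be the disjoint union of the normalisations of the irreducible components of the spectral curve, each repeated according to its multiplicity. Let $\lambda$ be the tautological holomorphic one-form on $\Sigma_a$, and let $(\alpha_j,\beta_j)$ be a symplectic basis of $H_1(\Sigma_a,\ZZ)$. Put
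\begin{equation}\label{eq:SAF}
\SAF(a)=\sum_j\Big(\int_{\alpha_j}2\re\lambda\Big)\wedge\Big(\int_{\beta_j}2\re\lambda\Big)\ \in\ \LR .
\end{equation}
Up to normalisation, this is the Sah--Arnoux--Fathi invariant of the measured foliation $\re\lambda$ \cite{Ar}. The rank of $s\in\LR$ is the largest $2k$ such that $s^k\neq0$ in $\Lambda^{2k}_\QQ\RR$. The \emph{spectral rank} of $Z$ is the largest rank of $\SAF(a)$ for $a\in\T(Z)$.

The Donagi--Pantev approach to geometric Langlands \cite{DP} rests on moving information between Hitchin fibres and local systems. On the Higgs side, the position of a cotangent fibre relative to the Hitchin fibration detects an algebraic property, namely wobbliness \cite{PP,Ze,PN}. Here we ask what the Hitchin fibration detects about subvarieties which are algebraic on the other side. Our subject is the correspondence itself, and we do not construct Hecke eigensheaves. The expectation coming from mirror symmetry \cite{KS,KNPS} is that $A$, with its real periods, is the tropicalisation of $\MB$ as a symplectic variety.

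In rank two, Papadopoulos--Penner \cite{PaPe} showed that the Weil--Petersson form degenerates to Thurston's form on measured foliations. Dumas \cite{Du}, extending a theorem of Hatcher \cite{Ha}, proved that the foliations obtained as limits from the $\SL_2$-characters of a three-manifold lie in an isotropic cone. He also identified Thurston's form with a stratified K\"ahler form on quadratic differentials. These are the main steps in his proof that skinning maps are finite-to-one, and the first relies on actions on trees. For general groups, the closest work is the proof of the geometric $P=W$ conjecture by Huang--Su \cite{HS} (see also \cite{Tr}, and \cite{Su} for the cohomological conjecture). They extend the rescaled Hitchin map to a logarithmic boundary of $\MB$. They also compare periods with residues, for monomial valuations on the dual boundary complex lying over regular values of $h$. An arbitrary subvariety need not approach that part of the boundary, and its cone may lie entirely inside the discriminant. We therefore need a statement valid for every degeneration and every spectral curve.

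\subsection*{Structure of the paper and summary of results}
Section \ref{sec:prel} gathers what we need about harmonic metrics, periods and symbols. In particular, $A$ is partitioned into smooth strata $S$, each carrying a K\"ahler form $\varpi_S$ defined by periods. A representation $\rho:\pi\to\SL_N(F)$ over a field has a \emph{symbol} $\rho_*[X]\in K_2(F)$. If $F$ has a non-archimedean absolute value, with logarithm $\nu$, the rule $\{x,y\}\mapsto\nu(x)\wedge\nu(y)$ turns the symbol into an element $\kappa(\rho)\in\LR$.

In Section \ref{sec:norms} we express $\kappa$ as an $\LR$-valued area on the building of norms. Section \ref{sec:limits} describes limits of harmonic metrics as maps to this building, including an exact distance formula at the branch points. In Section \ref{sec:main} we combine the two.

\begin{theorem*}[Theorem \ref{thm:symbol}]
Let $z_n\in\MB$ and $t_n\to+\infty$ satisfy $t_n^{-1}\cdot h(z_n)\to a$. Let $\rho$ be the limit representation, defined over the field of sequences of growth $e^{O(t_n)}$. Then $\kappa(\rho)=\SAF(a)$.
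\end{theorem*}

The left side only involves the topological surface, so $\SAF(a)$ is the same for all complex structures (Corollary \ref{cor:indep}). The formula also implies that the symplectic and spectral ranks are equal.

\begin{theorem*}[Theorem \ref{thm:ranks}]
For a closed algebraic subset $Z\subset\MB$ and $r\geq0$, the following are equivalent.
\begin{enumerate}
\item[(i)] The symplectic rank of $Z$ is at most $2r$.
\item[(ii)] $\SAF(a)$ has rank at most $2r$ for every $a\in\T(Z)$.
\item[(iii)] $\T(Z)$ is covered by countably many real analytic submanifolds of strata $S$ on which $\varpi_S$ has rank at most $2r$.
\end{enumerate}
\end{theorem*}

For $r=0$ this gives an analogue of Dumas's isotropic cone theorem for all groups and all isotropic subvarieties, together with its converse. It also bounds the size of $\T(Z)$ (Corollary \ref{cor:size}). As a further consequence, the Zariski closure in $\MB$ of a $k$-dimensional family of Higgs fields on a very stable bundle has symplectic rank at least $2k$ (Corollary \ref{cor:vs}). Section \ref{sec:par} treats parabolic Higgs bundles.

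\section{Local systems and spectral curves}\label{sec:prel}

We assume $N\geq3$. This is harmless, since adding a trivial summand changes none of our invariants. For a reductive group $G$, fix a closed embedding $G\subset\SL_N(\CC)$ and use the trace form to define Goldman's form. This form is then pulled back along the finite map from the $G$-character variety $\MB(G)$ to $\MB$. Our results apply to subvarieties of $\MB(G)$ by taking their images in $\MB$.

\subsection{Harmonic metrics}
A point $z\in\MB$ is the character of a semisimple flat bundle, which has a harmonic metric \cite{Co,Hi,Si}. The flat connection decomposes as $D+\varphi+\varphi^*$, with $D$ unitary and $\varphi$ a holomorphic Higgs field, and $h(z)$ is the characteristic polynomial of $\varphi$. Fix a conformal metric on $X$, a norm on $A$ and a finite symmetric generating set of $\pi$. The following estimates are standard.

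\begin{lemma}\label{lm:estimates}
For every $C_0$ there is $C$ such that, for all $t\geq1$ and $z\in\MB$:
\begin{enumerate}
\item If $|t^{-1}\cdot h(z)|\leq C_0$, then $\sup|\varphi|\leq Ct$ and $\int_X(|D\varphi|^2+|[\varphi,\varphi^*]|^2)\leq Ct^2$.
\item If $z$ is the character of a representation sending the generators to matrices of norm at most $e^{C_0t}$, then $|t^{-1}\cdot h(z)|\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Hitchin's equation and the Bochner formula give, for some $c>0$,
$$\Delta|\varphi|^2\geq c\big(|D\varphi|^2+|[\varphi,\varphi^*]|^2\big)-C|\varphi|^2 .$$
A normal nilpotent matrix is zero, and the eigenvalues of $\varphi$ are $O(t)$. By homogeneity, $|\varphi|^4\leq C(|[\varphi,\varphi^*]|^2+t^4)$. At a maximum of $|\varphi|$ we get $|\varphi|^4\leq C(|\varphi|^2+t^4)$, which gives the first bound. Integrating the Bochner inequality gives the second.

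(2) The semisimplification obeys the same bound, being the block diagonal part in a suitable unitary basis. Triangulate $X$, and send one lift of each vertex to the base point of $\SL_N(\CC)/\mathrm{SU}(N)$. Extend equivariantly by geodesic coning. As the target is nonpositively curved, this map has Lipschitz constant $O(t)$. Harmonic maps minimise energy, so $\int|\varphi|^2=O(t^2)$. Hence the coefficients of $h(z)$ satisfy $\int|a_i|^{2/i}=O(t^2)$. This suffices, since $A$ is finite dimensional.
\end{proof}

\subsection{Periods}\label{sec:periods}
Let $\eta_a=[2\re\lambda]\in H^1(\Sigma_a,\RR)$. Using the product $\RR\otimes\RR\to\LR$ on coefficients, \eqref{eq:SAF} reads
\begin{equation}\label{eq:cup}
\SAF(a)=\tfrac12\langle\eta_a\cup\eta_a,[\Sigma_a]\rangle .
\end{equation}
Let $L(a)\subset H^1(\Sigma_a,\QQ)$ be the smallest subspace whose real span contains $\eta_a$, and let $2k$ be the rank of the intersection form on it. Choose a basis of $L(a)$ consisting of $k$ orthogonal hyperbolic pairs followed by a basis of the radical. By minimality, the coordinates $y_1,y_2,\dots$ of $\eta_a$ are linearly independent over $\QQ$. Moreover,
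\begin{equation}\label{eq:normal}
\SAF(a)=y_1\wedge y_2+\dots+y_{2k-1}\wedge y_{2k}.
\end{equation}
So $\SAF(a)$ has rank $2k$, and it determines the $\QQ$-span of $y_1,\dots,y_{2k}$.

Given an irreducible subvariety of $A$, normalise the components of the family of spectral curves over it, and repeat them with their multiplicities. Over a dense open subset the result is smooth, with fibres $\Sigma_a$. By noetherian induction, $A$ has a finite partition into smooth locally closed \emph{strata} $S$, over each of which the curves $\Sigma_a$ form a smooth projective family mapping to $T^*X$. We fix any such partition. It can be chosen so that a given closed subvariety is a union of strata.

On a ball in $S$, the cohomology of the fibres is constant, and $\Pi(a)=\eta_a$ is a real analytic map to a symplectic vector space. Let $\varpi_S$ be minus the pullback of the intersection form by $\Pi$. On the open stratum this is a multiple of the usual special K\"ahler form. For the other strata in rank two, see \cite{Du}.

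\begin{lemma}\label{lm:kahler}
The form $\varpi_S$ is K\"ahler.
\end{lemma}

\begin{proof}
It is closed by construction. Let $\Lambda$ be the pullback of the Liouville form to the total space of the family. For $v\in T_aS$, contract $d\Lambda$ with a lift of $v$ and restrict to $\Sigma_a$. The result $\theta_v$ does not depend on the lift, since the fibres are curves. So it is holomorphic and $\CC$-linear in $v$. By Cartan's formula, $d\Pi(v)=[2\re\theta_v]$. Therefore $\varpi_S$ has type $(1,1)$, and $\varpi_S(v,iv)=4\int\re\theta_v\wedge\im\theta_v$ is positive unless $\theta_v=0$.

Where $\Sigma_a\to X$ is \'etale we have $\Lambda=y\,dx$, with $y$ a root of the characteristic polynomial, and $\theta_v=(\partial_vy)\,dx$. If $\theta_v=0$, all the roots are stationary along $v$. So are the coefficients, and $v=0$.
\end{proof}

\subsection{Symbols}\label{sec:symbols}
For units $x,y$ of a $\CC$-algebra $R$, put $g=\mathrm{diag}(x,x^{-1},1)$ and $g'=\mathrm{diag}(y,1,y^{-1})$. Let $\{x,y\}\in H_2(\SL(R),\ZZ)$ be the class of the bar cycle $[g|g']-[g'|g]$. By the theorems of Steinberg and Matsumoto \cite{Ma,Mi}, for a field $F\supset\CC$ and $N\geq3$ the group
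$$H_2(\SL_N(F),\ZZ)=H_2(\SL(F),\ZZ)=K_2(F)$$
is generated by these classes, subject to bimultiplicativity and $\{x,1-x\}=0$.

By a \emph{valuation} we mean the logarithm $\nu$ of a non-archimedean absolute value which is trivial on $\CC$. Either $\nu(x)=\nu(1-x)$ or one of these numbers is zero. So $\nu\wedge\nu:K_2(F)\to\LR$ is well defined. For $\rho:\pi\to\SL_N(F)$ we set
$$\kappa(\rho)=(\nu\wedge\nu)(\rho_*[X]).$$

\begin{lemma}\label{lm:character}
Over an algebraically closed field $F\supset\CC$, the symbol $\rho_*[X]$ depends only on the character of $\rho$.
\end{lemma}

\begin{proof}
A representation and its semisimplification are the fibres at $1$ and $0$ of a representation over $F[s]$, and $H_2(\SL(F[s]),\ZZ)=K_2(F[s])=K_2(F)$. Semisimple representations with equal characters are conjugate in $\SL_N(F)$.
\end{proof}

It is well known that Goldman's form comes from $K_2$ (see \cite{FG}). We recall why. Let $U$ be a smooth irreducible variety with a morphism to $\mathrm{Hom}(\pi,\SL_N)$. Goldman's form $\omega_U$ is obtained by evaluating on $[X]$ the cocycle
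$$(g,g')\longmapsto\tfrac12\tr(g^{-1}dg\wedge dg'\,g'^{-1}),$$
which is half the cup square of the crossed homomorphism $dg\,g^{-1}$. This cocycle sends $\{x,y\}$ to $d\log x\wedge d\log y$. Homology commutes with filtered colimits. So, after shrinking $U$ to an affine open subset, there are units $f_j,g_j$ such that
\begin{equation}\label{eq:dlog}
\rho_*[X]=\sum_j\{f_j,g_j\}\ \text{ in }H_2(\SL(\mathcal O(U)),\ZZ),\qquad \omega_U=\sum_jd\log f_j\wedge d\log g_j .
\end{equation}

\begin{definition}
The symplectic rank of an irreducible subvariety $Z\subset\MB$ is the generic rank of $\omega_U$, for any family $U$ dominating $Z$. For reducible $Z$ it is the maximum over the components.
\end{definition}

This does not depend on $U$. Indeed, embed the function fields of two such families in an algebraically closed extension of $\CC(Z)$, and apply Lemma \ref{lm:character}. Note that $Z$ may lie in the singular locus of $\MB$.

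With $U$ as in \eqref{eq:dlog}, choose a smooth projective compactification $\overline U$ with simple normal crossings boundary. At a scheme point $y\in\overline U$, let $x_1,\dots,x_c$ be local equations of the boundary components through $y$. Up to local units, $f_j=x^{m_j}$ and $g_j=x^{n_j}$ with $m_j,n_j\in\ZZ^c$. Put $b_y=\sum_jm_j\wedge n_j\in\Lambda^2\ZZ^c$. For $w\in\RR^c$, let $b_y(w)\in\LR$ be the image of $b_y$ under the map sending the $i$-th basis vector to $w_i$.

\begin{lemma}\label{lm:residues}
Let $k\geq1$.
\begin{enumerate}
\item If $\omega_U^k=0$, then $\kappa(\rho)^k=0$ for every valuation of $\CC(U)$.
\item If $\omega_U^k\neq0$, there is a closed point $y$ with $c=2k$ and $b_y^k\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients of $b_y^k$ are the $2k$-fold residues of the logarithmic form $\omega_U^k$ along the boundary strata through $y$. A valuation has a centre $y\in\overline U$, and then $\kappa(\rho)=b_y(\nu(x_1),\dots,\nu(x_c))$. This proves (1).

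By \cite{De}, a non-zero logarithmic $2k$-form has a non-zero class in $F^{2k}H^{2k}(U,\CC)$. The class of $\omega_U^k$ is real by \eqref{eq:dlog}. So it lies in $F^{2k}\cap\overline{F^{2k}}$, which meets $W_{4k-1}$ trivially. If all the $2k$-fold residues vanished, the class would lie in $W_{4k-1}$. Hence one of them is non-zero, and we take for $y$ a general point of the corresponding stratum.
\end{proof}

\section{Norms and areas}\label{sec:norms}

\subsection{Apartments}
Let $(\KK,\nu)$ be a valued field containing $\CC$, and $V=\KK^N$. We write norms logarithmically. Thus a \emph{norm} is a function on $V$ of the form
$$p\Big(\sum x_ie_i\Big)=\max_i\big(\nu(x_i)+p_i\big)$$
for some basis $e$ and some $(p_i)\in\RR^N$. The norms which are diagonal in $e$ form the \emph{apartment} $\Ap(e)\cong\RR^N$. The group $\GL(V)$ acts by $gp=p\circ g^{-1}$.

We refer to \cite{Pa1} for the following facts. A norm $p\in\Ap(e)$ induces a norm on $\Lambda^kV$, which is diagonal in the wedge products of the $e_i$ and independent of $e$. For every basis $v$ one has Hadamard's inequality
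\begin{equation}\label{eq:hadamard}
p(v_1\wedge\dots\wedge v_N)\leq\sum p(v_i),\quad\text{with equality if and only if }p\in\Ap(v).
\end{equation}
Any two norms $p,q$ lie in a common apartment. Their \emph{vector distance} $d(p,q)$ is the list of the numbers $q_i-p_i$ in decreasing order. The sum of its first $k$ entries is the maximum of $q-p$ on $\Lambda^kV\setminus\{0\}$, and the sum of its last $k$ entries is the minimum.

The next lemma belongs to the standard theory of buildings. We prove it in the form we need.

\begin{lemma}\label{lm:apartments}
\begin{enumerate}
\item $\Ap(e)\cap\Ap(e')$ is a closed convex polyhedron in $\Ap(e)$. On it, the two coordinate systems differ by a permutation and a translation.
\item For any norm $p$, every apartment is covered by finitely many apartments containing $p$.
\item Suppose that $d(p,q)+d(q,r)=d(p,r)$. Let $p,r\in\Ap(e)$, with $e$ ordered so that $r_i-p_i$ decreases. Then $q\in\Ap(e)$ and $q_i=p_i+d_i(p,q)$.
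\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $e'_j=\sum_ig_{ij}e_i$. By \eqref{eq:hadamard}, the intersection is defined by
$$\sum_j\max_i\big(\nu(g_{ij})+p_i\big)\leq\nu(\det g)+\sum_ip_i ,$$
so it is a closed convex polyhedron. Choose a permutation $\sigma$ with $\sum_j\nu(g_{\sigma(j)j})\geq\nu(\det g)$. The inequality then forces $p(e'_j)=\nu(g_{\sigma(j)j})+p_{\sigma(j)}$ for every $j$.

(2) Let $p\in\Ap(b)$ and $q\in\Ap(e)$. Choose $j$ maximising $p(e_j)-q(e_j)$. Then choose $i$ such that the coordinate function $\ell=b_i^*$ satisfies $p(e_j)=\nu(\ell(e_j))+p(b_i)$. For every $v\neq0$,
$$\nu(\ell(v))-\nu(\ell(e_j))\leq p(v)-p(e_j)\leq q(v)-q(e_j).$$
So $V=\KK e_j\oplus\ker\ell$ is orthogonal for both norms. On $\ker\ell$, the norm $p$ is diagonal in the remaining $b_k$, and $q$ is diagonal in the projections of the remaining $e_k$. These data depend only on the pair $(i,j)$, and we conclude by induction on $N$.

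(3) Put $\delta=d(p,q)$, $w_k=e_1\wedge\dots\wedge e_k$ and $w^k=e_k\wedge\dots\wedge e_N$. The function $r-p$ attains its maximum at $w_k$ and its minimum at $w^k$, on the respective exterior powers. By additivity, so does $q-p$. Thus $(q-p)(w_k)=\delta_1+\dots+\delta_k$ and $(q-p)(w^k)=\delta_k+\dots+\delta_N$. The natural map
$$\Lambda^kV\otimes\Lambda^{N-k+1}V\longrightarrow V\otimes\Lambda^{k-1}V\otimes\Lambda^{N-k+1}V\longrightarrow V\otimes\Lambda^NV$$
does not increase the norms induced by $q$, as one sees in a diagonal basis. It sends $w_k\otimes w^k$ to $\pm e_k\otimes w_N$. Hence
$$q(e_k)\leq q(w_k)+q(w^k)-q(w_N)=p_k+\delta_k .$$
The right sides add up to $q(w_N)$. By \eqref{eq:hadamard}, all of these are equalities and $q\in\Ap(e)$.
\end{proof}

\subsection{The area cocycle}
Let $C_m$ be the free abelian group on the $(m+1)$-tuples of norms which lie in a common apartment, with the usual boundary map. For such a triple define
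$$\mathrm{area}(p,q,r)=\tfrac12\sum_i(q_i-p_i)\wedge(r_i-q_i)\ \in\ \LR .$$
By Lemma \ref{lm:apartments}(1), this does not depend on the apartment, and so it is $\GL(V)$-invariant. It is a cocycle, since on each apartment it is a sum of cup squares of coboundaries.

\begin{lemma}\label{lm:acyclic}
The complex $C_\bullet$ is a resolution of $\ZZ$.
\end{lemma}

\begin{proof}
For a non-empty subset $P$ of an apartment, the complex $C(P)$ of all tuples in $P$ has the homology of a point. A given cycle lies in a finite sum $\sum_iC(\Ap_i)$, with $\Ap_i$ apartments. Fix a norm $p$, and cover the $\Ap_i$ by finitely many apartments $\Ap'_j$ containing $p$. The complex $\sum_jC(\Ap'_j)$ is a cone with vertex $p$, so it has the homology of a point.

Now add the $C(\Ap_i)$ one at a time. The intersection of $C(\Ap_i)$ with the preceding sum is $\sum_lC(P_l)$, where the $P_l$ are finitely many closed convex polyhedra covering $\Ap_i\cong\RR^N$. Since $C(P)\cap C(P')=C(P\cap P')$, this complex has the homology of the nerve of the cover. The nerve is contractible by the nerve theorem. By Mayer--Vietoris, the total sum has the homology of a point.
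\end{proof}

Let $\wX$ be the universal cover of $X$.

\begin{proposition}\label{prop:area}
Let $\rho:\pi\to\SL_N(\KK)$, and fix a triangulation of $X$ with ordered vertices. Let $f$ be a $\rho$-equivariant map from the vertices of $\wX$ to norms, sending the vertices of each triangle into an apartment. Then
$$\kappa(\rho)=\sum\pm\,\mathrm{area}\big(f(x_0),f(x_1),f(x_2)\big).$$
The sum runs over one lift of each triangle of $X$, with signs given by the orientation.
\end{proposition}

\begin{proof}
By Lemma \ref{lm:acyclic}, for any group mapping to $\SL_N(\KK)$, a free resolution of $\ZZ$ maps equivariantly to $C_\bullet$, uniquely up to homotopy. So the area defines a class $c\in H^2(\SL_N(\KK),\LR)$, whose pullbacks can be computed with any such chain map. The simplicial chains of $\wX$ are a free resolution for $\pi$. Hence the sum in the statement is $\langle c,\rho_*[X]\rangle$.

For the diagonal subgroup, use the chain map $(g_0,\dots,g_m)\mapsto(g_0p,\dots,g_mp)$, with $p$ in the standard apartment. It shows that $c$ takes the value $\sum_i\nu(g_{ii})\wedge\nu(g'_{ii})$ on $[g|g']-[g'|g]$. Thus $\langle c,\{x,y\}\rangle=\nu(x)\wedge\nu(y)$. These classes generate $H_2(\SL_N(\KK),\ZZ)$.
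\end{proof}

\section{Limits of harmonic metrics}\label{sec:limits}

Throughout this section, $z_n\in\MB$ and $t_n\to+\infty$ satisfy $t_n^{-1}\cdot h(z_n)\to a$.

\subsection{The limit map}\label{sec:limitmap}
The construction is that of \cite{Pa2,KNPS}. Fix a non-principal ultrafilter $\Uu$. For a complex sequence with $|x_n|\leq e^{O(t_n)}$, put $\nu(x)=\lim_\Uu t_n^{-1}\log|x_n|$. The ring of such sequences, modulo those with $\nu=-\infty$, is a valued field $\KK$.

Trivialise the flat bundle of $z_n$ on $\wX$, so that the harmonic metric $\|\cdot\|_{n,x}$ is the standard one at a base point. For a flat section $v$, Lemma \ref{lm:estimates} gives
\begin{equation}\label{eq:lip}
\big|\,d\log\|v\|_{n,x}\big|\leq Ct_n .
\end{equation}
So the monodromy matrices have entries of size at most $e^{O(t_n)}$. They define the \emph{limit representation} $\rho:\pi\to\SL_N(\KK)$. For $x\in\wX$ and $v=(v_n)\in V=\KK^N$, set
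$$f(x)(v)=\lim_\Uu t_n^{-1}\log\|v_n\|_{n,x}.$$
Given $x$ and $y$, choose bases which are orthonormal at $x$ and orthogonal at $y$. By \eqref{eq:lip} they define a basis of $V$, in which $f(x)$ and $f(y)$ are diagonal. So $f$ is a $\rho$-equivariant map to norms. Moreover, $d(f(x),f(y))$ is the limit of $t_n^{-1}$ times the logarithms of the singular values of parallel transport from $x$ to $y$. By \eqref{eq:lip}, it is continuous in $(x,y)$.

\subsection{Monotone paths}
There is a finite set $B\subset X$ outside of which the roots of $a$ are locally holomorphic one-forms $\lambda_1,\dots,\lambda_N$, each difference $\lambda_i-\lambda_j$ being identically zero or nowhere zero. Write $\widetilde B$ for its preimage in $\wX$, and put $\mu_i=-2\re\lambda_i$. A smooth immersed path $\gamma$ in $\wX\setminus\widetilde B$ is \emph{monotone} if $(\mu_i-\mu_j)(\gamma')$ never vanishes when $\lambda_i\neq\lambda_j$.

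For rays of Higgs bundles with reduced spectral curve, the next statement was conjectured in \cite{KNPS} and proved by Mochizuki \cite{Mo}, with much sharper error terms. We need arbitrary sequences and arbitrary $a$, so we give a direct argument.

\begin{proposition}\label{prop:wkb}
If $\gamma:[0,1]\to\wX\setminus\widetilde B$ is monotone, then $d(f(\gamma(0)),f(\gamma(1)))$ is the list of the numbers $\int_\gamma\mu_i$ in decreasing order.
\end{proposition}

\begin{proof}
Extend $\gamma=\gamma_0$ to a family of monotone paths $\gamma_\tau$, $0\leq\tau\leq\tau_0$, such that $(s,\tau)\mapsto\gamma_\tau(s)$ is an immersion. Number the roots so that $\mu_i(\gamma_\tau')$ decreases with $i$. By Lemma \ref{lm:estimates} and Fubini's theorem, there are $\tau_n$ such that
$$\int_{\gamma_{\tau_n}}\big(|D\varphi_n|^2+|[\varphi_n,\varphi_n^*]|^2\big)\leq Ct_n^2 ,$$
with $C$ independent of $n$. Let $\tau=\lim_\Uu\tau_n$. It suffices to prove the statement for $\gamma_\tau$. Indeed, $\tau_0$ is arbitrarily small, and both sides are continuous in $\tau$.

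Take a $D$-parallel unitary frame along $\gamma_{\tau_n}$. The matrices $\psi_n(s)=t_n^{-1}\varphi_n(\gamma'_{\tau_n}(s))$ are bounded in $W^{1,2}([0,1])$, and $[\psi_n,\psi_n^*]\to0$ in $L^2$. By Arzel\`a--Ascoli, they converge uniformly along $\Uu$ to a continuous family of normal matrices, with eigenvalues $\lambda_i(\gamma_\tau')$. Flat sections solve
$$v'=t_nH_nv,\qquad H_n=-(\psi_n+\psi_n^*).$$
The uniform limit of $H_n$ is Hermitian, with eigenvalues $\mu_i(\gamma_\tau')$. These have constant multiplicities.

Pass to the $k$-th exterior power, keeping the notation. The limit $H$ has top eigenvalue $m=(\mu_1+\dots+\mu_k)(\gamma_\tau')$, of constant multiplicity. Any other eigenvalue is at most $m-\delta$, for some $\delta>0$. We must show that the transport operator $T_n$ satisfies
$$\lim_\Uu t_n^{-1}\log\|T_n\|=\int_0^1m .$$
Gronwall's lemma gives the upper bound.

For the lower bound, fix $0<\epsilon<\delta/4$. Choose a continuous unitary change of frame which makes the top eigenspace of $H$ constant, and approximate it by a smooth one. In the new frame the equation is $v'=t_n(H_0+R_n)v$. Here $H_0$ is Hermitian and block diagonal, equal to $m$ on the first block and at most $m-\delta$ on the second. Also $\|R_n\|\leq\epsilon$ for $\Uu$-almost all $n$. Write $v=(v_1,v_2)$. Then
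\begin{align*}
(\log|v_1|)'&\geq t_n(m-2\epsilon)&&\text{when }|v_2|\leq|v_1|,\\
(\log|v_2|)'&\leq t_n(m-\delta+2\epsilon)&&\text{when }|v_2|=|v_1|.
\end{align*}
So a non-zero solution with $v_2(0)=0$ stays in the cone $|v_2|\leq|v_1|$, and $t_n^{-1}\log\|T_n\|\geq\int m-2\epsilon$. Let $\epsilon\to0$.
\end{proof}

As in \cite{KNPS}, this implies that $f$ is locally flat.

\begin{corollary}\label{cor:flat}
Every $x\in\wX\setminus\widetilde B$ has a neighbourhood which $f$ maps into an apartment, with coordinates satisfying $df_i=\mu_i$.
\end{corollary}

\begin{proof}
Take a short monotone segment through $x$, from $x_-$ to $x_+$. Every $y$ near $x$ lies on a monotone path from $x_-$ to $x_+$ which is $C^1$-close to it. The ordering of the $\mu_i$ is the same along all these paths. By Proposition \ref{prop:wkb}, $d(f(x_-),f(y))=(\int_{x_-}^y\mu_i)_i$, and the vector distances between $f(x_-)$, $f(y)$ and $f(x_+)$ add up. Apply Lemma \ref{lm:apartments}(3).
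\end{proof}

\subsection{Branch points}
The area is not a continuous function of a triangle, so small discs around $B$ cannot be neglected. We need an exact description of $f$ there.

Let $x\in\widetilde B$. Take a disc with coordinate $w$, covering a disc around $x$ and ramified only at $w=0$, on which the $\lambda_i$ are single valued and holomorphic. Put $u_i(w)=\int_0^w\mu_i$. We write $f(w)$ for the value of $f$ at the image of $w$.

\begin{proposition}\label{prop:branch}
For all $w$ near $0$, the vector $d(f(x),f(w))$ is the list of the numbers $u_i(w)$ in decreasing order.
\end{proposition}

\begin{proof}
Let $g_1,\dots,g_s$ be the non-zero functions among the $u_i-u_j$, and let $g_0=|w|^2$. On a small punctured disc $\Delta^*$ these have no critical points. Shrinking $\Delta^*$, the union $Y$ of their zero sets is a finite disjoint union of analytic arcs issuing from $0$. We may also assume that, along each arc, every $g_l$ is either identically zero, or nowhere zero with $d\log|g_l|>0$ in the outward direction.

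We claim that, after shrinking again, there is a smooth vector field $\xi$ on $\Delta^*$ with
\begin{equation}\label{eq:field}
\xi(g_l)=c_lg_l,\qquad c_l\text{ smooth and positive},\qquad l=0,\dots,s.
\end{equation}
This condition is preserved by partitions of unity, so it can be checked locally.

Near a point of $Y$, choose coordinates $(\sigma,\tau)$ with $Y=\{\tau=0\}$ and $\sigma$ increasing outwards. Each $g_l$ is either $\tau$ times a nowhere zero function, or nowhere zero with $\partial_\sigma\log|g_l|>0$. So $\xi=\partial_\sigma+C\tau\partial_\tau$ works near that point, for large $C$.

At a point outside $Y$, it suffices that $0$ is not in the convex hull of the covectors $d(g_l^2)$. We argue as in the construction of the Milnor fibration. The set of points outside $Y$ where this fails is subanalytic. If it accumulated at $0$, the curve selection lemma would give an analytic arc in it issuing from $0$. Along that arc each $g_l^2$ is analytic, positive, and tends to $0$ at the origin. So all the $g_l^2$ have positive derivative near the origin, and no convex combination of their differentials vanishes there. This contradiction proves the claim.

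Let $w\in\Delta^*\setminus Y$. By \eqref{eq:field} for $l=0$, its backward trajectory under $\xi$ tends to $0$. By \eqref{eq:field} for $l\geq1$, neither $g_l$ nor $\xi(g_l)$ vanishes along it. So its compact segments project to monotone paths. Apply Proposition \ref{prop:wkb}, and let the initial point tend to $0$. This proves the statement on $\Delta^*\setminus Y$, and it extends to $Y$ by continuity.
\end{proof}

\begin{corollary}\label{cor:cone}
A small circle around $x$ is a finite union of closed arcs $I$ with the following property. There is an apartment containing $f(x)$ and $f(I)$, in which $f(y)_i-f(x)_i=u_i(y)$ for all $y\in I$, for a continuous determination of the $u_i$ on $I$.
\end{corollary}

\begin{proof}
By Corollary \ref{cor:flat}, the circle is a finite union of closed arcs, each mapped to an apartment by the functions $u_i+\text{const}$. By Lemma \ref{lm:apartments}, this apartment is covered by finitely many closed polyhedra, each lying in an apartment with $f(x)$. An affine function of the $u_i$ is real analytic along the closed arc, so it vanishes identically or at finitely many points. After subdividing, each arc $I$ therefore maps into one polyhedron.

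We obtain an apartment in which $f(y)_i-f(x)_i=u_i(y)+b_i$ for $y\in I$, with constants $b_i$. By Proposition \ref{prop:branch}, for every $y\in I$ there is a permutation $\sigma$ such that $u_i(y)+b_i=u_{\sigma(i)}(y)$ for all $i$. One $\sigma$ works for infinitely many $y$, hence for all $y\in I$ by analyticity. Renumber the coordinates by $\sigma$.
\end{proof}

\section{Symbols are periods. The compact case}\label{sec:main}

\begin{theorem}\label{thm:symbol}
Let $z_n\in\MB$ and $t_n\to+\infty$ satisfy $t_n^{-1}\cdot h(z_n)\to a$. Let $\rho$ be the limit representation of Section \ref{sec:limitmap}, or any representation with the same character over a valued extension of $\KK$. Then
$$\kappa(\rho)=\SAF(a).$$
\end{theorem}

\begin{proof}
Valuations extend to algebraic closures. So by Lemma \ref{lm:character} we may take $\rho$ to be the limit representation.

Choose disjoint small discs around the points of $B$, with boundaries divided into arcs as in Corollary \ref{cor:cone}. Triangulate the complement of their interiors so that the endpoints of the arcs are vertices, and so finely that Corollary \ref{cor:flat} applies to each triangle. Then triangulate each disc as the cone over its boundary, and order the vertices. The branch points of $\Sigma_a\to X$ are vertices. So the triangulation lifts to $\Sigma_a$, with $N$ triangles above each triangle of $X$.

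Let $\eta$ be the simplicial cocycle on $\Sigma_a$ obtained by integrating $2\re\lambda$ along edges. Let $(x_0,x_1,x_2)$ be a triangle of $\wX$, and let $(x_0^i,x_1^i,x_2^i)$, $1\leq i\leq N$, be the triangles of $\Sigma_a$ above its image. By Corollaries \ref{cor:flat} and \ref{cor:cone}, the norms $f(x_0),f(x_1),f(x_2)$ lie in an apartment in which
$$f(x_k)_i-f(x_j)_i=-\eta(x_j^i,x_k^i).$$
Proposition \ref{prop:area} now gives
$$\kappa(\rho)=\tfrac12\sum\pm\sum_{i=1}^N\eta(x_0^i,x_1^i)\wedge\eta(x_1^i,x_2^i)=\tfrac12\langle\eta\cup\eta,[\Sigma_a]\rangle .$$
By \eqref{eq:cup}, this is $\SAF(a)$.
\end{proof}

\begin{corollary}\label{cor:indep}
In the setting of Theorem \ref{thm:symbol}, let $h'$ be the Hitchin map of another complex structure on the same oriented surface. Then $t_n^{-1}\cdot h'(z_n)$ is bounded, and each of its limit points $a'$ satisfies $\SAF(a')=\SAF(a)$.
\end{corollary}

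\begin{proof}
Boundedness follows from \eqref{eq:lip} and Lemma \ref{lm:estimates}(2). Pass to a subsequence converging to $a'$. The two limit representations have the same character, so Theorem \ref{thm:symbol} applies.
\end{proof}

\begin{theorem}\label{thm:ranks}
For a closed algebraic subset $Z\subset\MB$ and $r\geq0$, the following are equivalent.
\begin{enumerate}
\item[(i)] The symplectic rank of $Z$ is at most $2r$.
\item[(ii)] $\SAF(a)$ has rank at most $2r$ for every $a\in\T(Z)$.
\item[(iii)] $\T(Z)$ is covered by countably many real analytic submanifolds of strata $S$ on which $\varpi_S$ has rank at most $2r$.
\end{enumerate}
In particular, the symplectic and spectral ranks of $Z$ are equal.
\end{theorem}

\begin{proof}
The cone of a finite union is the union of the cones, so we may assume $Z$ irreducible. Cover each stratum by countably many balls, on which $\Pi$ is defined.

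(i)$\Rightarrow$(ii). Take an irreducible component of the preimage of $Z$ in $\mathrm{Hom}(\pi,\SL_N)$ which dominates $Z$. It is closed and conjugation invariant, so it maps onto $Z$. Let $U$ be a resolution of its singularities. By hypothesis, $\omega_U^{r+1}=0$.

Let $a\in\T(Z)$, and let $\rho$ be the limit representation of a sequence in $Z$ defining $a$. Its character is a $\KK$-point of $Z$, and it lifts to a point $u\in U(\overline\KK)$. Extend $\nu$ to $\overline\KK$. Then $u$ defines a valuation on the function field of an irreducible subvariety $U'\subset U$. On the smooth locus of $U'$, Goldman's form is the restriction of $\omega_U$. By Lemma \ref{lm:residues}(1), the representation $\rho_u$ given by $u$ satisfies $\kappa(\rho_u)^{r+1}=0$. By Theorem \ref{thm:symbol}, $\SAF(a)^{r+1}=0$.

(ii)$\Rightarrow$(iii). By Section \ref{sec:periods}, in each ball $\T(Z)$ is covered by the sets $\Pi^{-1}(L\otimes\RR)$. Here $L$ runs over the countably many rational subspaces on which the intersection form has rank at most $2r$. Each of these sets is real analytic, hence a countable union of real analytic submanifolds. On them, $\varpi_S$ has rank at most $2r$.

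(iii)$\Rightarrow$(i). Put $k=r+1$. Suppose that $\omega_U^k\neq0$ for a family $U$ dominating $Z$ and satisfying \eqref{eq:dlog}. Let $y$ be as in Lemma \ref{lm:residues}(2), and complete $x_1,\dots,x_{2k}$ to local coordinates at $y$. For $w\in\RR_{>0}^{2k}$, consider the points
$$u_n=(e^{-nw_1},\dots,e^{-nw_{2k}},0,\dots,0)\in U,$$
with images $z_n\in Z$, and put $t_n=n$. Regular functions on $U$ have size at most $e^{O(n)}$ along this sequence. By Lemma \ref{lm:estimates}(2), after passing to a subsequence, $t_n^{-1}\cdot h(z_n)$ tends to some $a(w)\in\T(Z)$. Evaluation at the $u_n$ is a homomorphism $\mathcal O(U)\to\KK$, under which $\nu(f_j)=-m_j\cdot w$ and $\nu(g_j)=-n_j\cdot w$. So \eqref{eq:dlog} and Theorem \ref{thm:symbol} give
$$\SAF(a(w))=b_y(w).$$

Assume that the $w_i$ are linearly independent over $\QQ$, which holds for almost every $w$. Then $b_y(w)$ has rank $2k$. So the quotient of $L=L(a(w))$ by its radical has dimension $2k$. A symplectic basis of this quotient gives a projection $P:L\otimes\RR\to\RR^{2k}$. By \eqref{eq:normal}, the coordinates of $P\Pi(a(w))$ have the same $\QQ$-span as those of $w$. Hence
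\begin{equation}\label{eq:sard}
w\in g\,P\,\Pi\big(R\cap\Pi^{-1}(L\otimes\RR)\big)
\end{equation}
for some $g\in\GL_{2k}(\QQ)$ and one of the submanifolds $R$ in (iii).

The set $R\cap\Pi^{-1}(L\otimes\RR)$ is a countable union of real analytic submanifolds. On each of them, $P\Pi$ pulls back the symplectic form of $\RR^{2k}$ to $-\varpi_S$, which has rank less than $2k$. So $P\Pi$ is nowhere a submersion, and by Sard's theorem the right side of \eqref{eq:sard} has measure zero. There are only countably many choices for the ball, $R$, $L$, $P$ and $g$. This contradicts the fact that \eqref{eq:sard} holds for almost every $w$.
\end{proof}

\begin{corollary}\label{cor:size}
Let $G$ be reductive, and let $d$ be the dimension of its Hitchin base.
\begin{enumerate}
\item If $Z\subset\MB(G)$ has symplectic rank $2r$, then $\T(Z)$ has Hausdorff dimension at most $d+r$.
\item Let $M$ be a compact oriented three-manifold with boundary $X$, and let $Z$ be the closure of the set of $G$-characters which extend to $M$. Then $\SAF$ vanishes on $\T(Z)$. This cone is covered by countably many isotropic submanifolds, of real dimension at most $d$.
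\end{enumerate}
\end{corollary}

\begin{proof}
(1) Choose the strata so that the closure of the image of the Hitchin base of $G$ is a union of them. Those which meet $\T(Z)$ have complex dimension $s\leq d$. On a submanifold of real dimension $m$, the non-degenerate form $\varpi_S$ has rank at least $2(m-s)$. So the submanifolds in (iii) have $m\leq d+r$.

(2) The class $[X]$ vanishes in $H_2(\pi_1(M),\ZZ)$. So $\omega_U=0$ for every family of representations of $\pi_1(M)$, and $r=0$.
\end{proof}

Recall that a $G$-bundle $E$ is \emph{very stable} if it has no non-zero nilpotent Higgs field. For stable $E$, this is equivalent to finiteness of the Hitchin map on $H^0(X,\ad E\otimes K)$ \cite{PP,Ze}.

\begin{corollary}\label{cor:vs}
Let $W\subset\MD$ be an irreducible constructible subset. Its Zariski closure $Z$ in $\MB$ has symplectic rank at least $2\dim h(W)$.

In particular, let $G$ be semisimple, and let $E$ be a stable and very stable $G$-bundle. The local systems attached to a $k$-dimensional subvariety of $H^0(X,\ad E\otimes K)$ lie in no closed algebraic subset of symplectic rank less than $2k$.
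\end{corollary}

\begin{proof}
Put $k=\dim h(W)$. The closure of $\{(s\cdot a,s):a\in h(W),\ s\in\CC^\times\}$ in $A\times\CC$ is flat over $\CC$. Its fibre $W_0$ at $s=0$ is non-empty, of dimension $k$. Flat maps are open, so $W_0\subset\T(Z)$.

Some non-empty open subset of $W_0$ is a $k$-dimensional complex submanifold of a ball in a stratum. By Lemma \ref{lm:kahler}, $\varpi_S$ has rank $2k$ on it. If the intersection form has rank less than $2k$ on $L$, then $\Pi^{-1}(L\otimes\RR)$ meets this submanifold in a closed set with empty interior. By Baire's theorem, $\SAF(a)$ has rank at least $2k$ for some $a\in W_0$. Apply Theorem \ref{thm:ranks}. The last statement follows from finiteness of $h$.
\end{proof}

\begin{remark}
The converse in Theorem \ref{thm:ranks} concerns the cone of a given subvariety. We do not prove that every $a$ with $\SAF(a)=0$ lies in the cone of some algebraic Lagrangian.
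\end{remark}

\section{Parabolic Higgs bundles}\label{sec:par}

The case of rational parabolic weights follows by passing to a cover. Let $\Gamma$ be the fundamental group of $X$ with orbifold points along a reduced divisor $D$, and let $\MB(\Gamma)$ be its character variety. Its points correspond to polystable strongly parabolic Higgs bundles of parabolic degree zero, with rational weights given by the local monodromies \cite{Si2,Bi}.

Choose a torsion free normal subgroup of $\Gamma$ of finite index $e$. It is the fundamental group of a compact curve $Y$, with a Galois cover $q:Y\to X$ of degree $e$. The Hitchin map satisfies $h(z|_Y)=q^*h(z)$. So it takes values in the space $A_\Gamma$ of meromorphic characteristic polynomials whose pullback to $Y$ is holomorphic.

For $a\in A_\Gamma$, the curve $\Sigma_{q^*a}$ is the normalisation of $\Sigma_a\times_XY$, and its tautological form is the pullback of $\lambda$. Hence $\lambda$ is holomorphic on $\Sigma_a$, and $\SAF(a)$ and $\varpi_S$ are defined as before. Symbols and Goldman's form are defined using the class $[X]=e^{-1}[Y]\in H_2(\Gamma,\QQ)$.

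\begin{theorem}
Theorem \ref{thm:ranks} holds for closed algebraic subsets of $\MB(\Gamma)$.
\end{theorem}

\begin{proof}
Let $Z'$ be the closure of the image of $Z$ in the character variety of $Y$. Restricting a family to $\pi_1(Y)$ multiplies Goldman's form by $e$. So $Z$ and $Z'$ have the same symplectic rank. Since $h$ is continuous and $q^*$ is a linear injection, $\T(Z')=q^*\T(Z)$.

The map $\Sigma_{q^*a}\to\Sigma_a$ has degree $e$. So $\SAF(q^*a)=e\cdot\SAF(a)$, and on compatible strata the K\"ahler forms also differ by the factor $e$. Each of the three conditions therefore holds for $Z$ if and only if it holds for $Z'$.
\end{proof}

\begin{thebibliography}{KNPS}

\bibitem[Ar]{Ar} P. Arnoux, \emph{\'Echanges d'intervalles et flots sur les surfaces}, in: Th\'eorie ergodique, Monogr. Enseign. Math. 29 (1981).

\bibitem[Bi]{Bi} I. Biswas, \emph{Parabolic bundles as orbifold bundles}, Duke Math. J. 88 (1997).

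\bibitem[Co]{Co} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).

\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[DP]{DP} R. Donagi, T. Pantev, \emph{Geometric Langlands and non-abelian Hodge theory}, Surveys in Differential Geometry XIII (2009).

\bibitem[Du]{Du} D. Dumas, \emph{Skinning maps are finite-to-one}, Acta Math. 215 (2015).

\bibitem[FG]{FG} V. Fock, A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem[Go]{Go} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem[Ha]{Ha} A. Hatcher, \emph{On the boundary curves of incompressible surfaces}, Pacific J. Math. 99 (1982).

\bibitem[Hi]{Hi} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).

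\bibitem[HS]{HS} P. Huang, T. Su, \emph{The geometric $P=W$ conjecture for reductive groups}, arXiv:2612.20976.

\bibitem[KNPS]{KNPS} L. Katzarkov, A. Noll, P. Pandit, C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).

\bibitem[KS]{KS} M. Kontsevich, Y. Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, in: The unity of mathematics, Progr. Math. 244 (2006).

\bibitem[Ma]{Ma} H. Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. 2 (1969).

\bibitem[Mi]{Mi} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72 (1971).

\bibitem[Mo]{Mo} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. 9 (2016).

\bibitem[PaPe]{PaPe} A. Papadopoulos, R. Penner, \emph{The Weil--Petersson symplectic structure at Thurston's boundary}, Trans. Amer. Math. Soc. 335 (1993).

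\bibitem[Pa1]{Pa1} A. Parreau, \emph{Immeubles affines: construction par les normes et \'etude des isom\'etries}, Contemp. Math. 262 (2000).

\bibitem[Pa2]{Pa2} A. Parreau, \emph{Compactification d'espaces de repr\'esentations de groupes de type fini}, Math. Z. 272 (2012).

\bibitem[PP]{PP} C. Pauly, A. Pe\'on-Nieto, \emph{Very stable bundles and properness of the Hitchin map}, Geom. Dedicata 198 (2019).

\bibitem[PN]{PN} A. Pe\'on-Nieto, \emph{Equality of the wobbly and shaky loci}, arXiv:2007.13447.

\bibitem[Si1]{Si} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[Si2]{Si2} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).

\bibitem[Su]{Su} T. Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.

\bibitem[Tr]{Tr} \emph{Trace coordinates at infinity and the geometric $P=W$ conjecture}, preprint, arXiv:2612.26816.

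\bibitem[Ze]{Ze} H. Zelaci, \emph{On very stability of principal $G$-bundles}, Geom. Dedicata 204 (2020).

\end{thebibliography}

\end{document}
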